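\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newcommand{\bC}{{\bf C}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cX}{{\cal X}}
\newcommand{\Proj}{{\rm Proj}\,}
\newcommand{\ord}{{\rm ord}}
\begin{document}
\title{Toric mutations, K\"ahler--Einstein limits and the power in the partial $C^0$ estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the power of the anticanonical bundle which is needed to see limits of K\"ahler--Einstein manifolds in projective space. Donaldson and Sun \cite{DS} proved Tian's partial $C^0$ estimate for these manifolds: in each dimension $n$ there is a power $k$ for which the Bergman kernel of $K_X^{-k}$ has a positive lower bound, uniform over all K\"ahler--Einstein Fano $n$-folds $X$. Write $k(n)$ for the least such power. We show that it is doubly exponential. For all large $n$,
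$$ 2^{2^{n/50}}\ \leq\ k(n)\ \leq\ 4^{(n+1)^n}. $$
The lower bound is the new part. More precisely, we prove three things.
\begin{itemize}
\item Every integer $r\geq 3$ is the Gorenstein index of a point on a Gromov--Hausdorff limit of K\"ahler--Einstein Fano manifolds of dimension $O(\log r)$ (Theorem 1).
\item For large $n$, a uniform power must be divisible by every positive integer up to $2^{n/50}$. This is so within a single family of Picard number one, the double covers of $\bP^n$ branched in degree $2n$ (Theorem 2).
\item For manifolds of anticanonical degree at least $n!/13^n$, the double logarithm of the least uniform power has order exactly $n$ (Theorem 3).
\end{itemize}

In \cite{D}, Donaldson studied the limits of a sequence of Fano manifolds under the embeddings given by higher and higher powers of $K^{-1}$. He asked whether these limits eventually settle down, and related this to the existence of an algebraic structure on the Gromov--Hausdorff limit. He also observed that practical use of the theory would require the relevant multiplicity to be small. The algebraic structure was constructed in \cite{DS}, and the same circle of ideas led to the existence theorem \cite{CDS}. The proof in \cite{DS} is by compactness, and says nothing about the size of $k(n)$.

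The cases in which all the limits have been found suggest a small answer. For del Pezzo surfaces the possibilities are very restricted \cite{T,OSS}. For intersections of two quadrics and for cubics the limits are Gorenstein; see \cite{SS,LX}, and \cite{LiuXu} for recent work in all dimensions. For hypersurfaces of higher degree, describing the limits is one of the open problems in \cite{XZ2}. Very large indices are known among singular Calabi--Yau varieties \cite{ETW}, but a limit of Fano manifolds must be both smoothable and K-polystable, and these requirements pull against each other. The plane has toric degenerations of arbitrarily large index \cite{HP}, and all of them are unstable.

Our construction has two stages. First we degenerate $\bP^n$ to a toric variety by a chain of mutations, in the sense of \cite{ACGK,I}. The chain reads the binary digits of $r$, using at most five variables for each, and creates a point of index $r$. Although $r$ is exponentially large, the toric variety is only moderately unstable. Second, we remove the instability by passing to a branched double cover. The stabilising effect of a branch divisor is familiar from \cite{AGP,De,ADL}. The difficulty here is that the branch divisor has degree $2n$, which is tiny compared with $r$, so it is forced through the bad point. A rounding argument shows that there are nevertheless enough monomials of this degree.

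Section 2 contains the definitions and a criterion for the stability of a double cover. The chain is constructed in Section 3, and Theorems 1 and 2 are deduced in Section 4. Section 5 gives a second family of examples, proving Theorem 3, and two deferred proofs.

\section{Basic definitions}

\subsection{Bergman kernels and limits}

Let $X$ be a Fano manifold with a metric satisfying ${\rm Ric}(\omega)=\omega$. Put $\rho_k=\sum|s_\alpha|^2$, where $(s_\alpha)$ is an $L^2$-orthonormal basis of $H^0(X,K_X^{-k})$.

\begin{defn}
A positive integer $k$ is a uniform power for a class of K\"ahler--Einstein Fano manifolds if there is a $b>0$ such that $\rho_k\geq b$ at every point of every manifold in the class.
\end{defn}

We use the following results of \cite{DS}. For each $k$, holomorphic sections of $K_X^{-k}$ obey
\begin{equation}\label{grad}
\sup|s|+\sup|\nabla s|\leq C(n,k)\,\Vert s\Vert_{L^2}.
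\end{equation}
Any sequence $X_i$ of K\"ahler--Einstein Fano $n$-folds has a subsequence converging in the Gromov--Hausdorff sense to a Fano variety $X_\infty$ with log terminal singularities. The metrics and complex structures converge smoothly over the regular set, and no volume is lost. The limit metric is K\"ahler--Einstein, and the induced metric on $-K_{X_\infty}$ has locally bounded potentials. For some $k_1$, suitable $(-k_1K)$-embeddings of the $X_i$ converge in the Hilbert scheme to such an embedding of $X_\infty$.

\begin{lem}\label{bergman}
Let $X_i\rightarrow X_\infty$ be such a convergent sequence.
\begin{enumerate}
\item If $\rho_k\geq b>0$ on all the $X_i$, then $-kK_{X_\infty}$ is Cartier.
\item If $-kK_{X_\infty}$ is Cartier and globally generated, then $\liminf_i\min_{X_i}\rho_k>0$.
\end{enumerate}
\end{lem}
This is implicit in \cite{DS}; a proof is in (5.2). The {\it index} of a point of $X_\infty$ is the least positive $r$ such that $rK_{X_\infty}$ is Cartier there.

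For a prime divisor $E$ over a projective variety $Y$ with an ample $\bQ$-divisor $H$, write $A_{Y,\Delta}(E)$ for the log discrepancy with respect to a boundary $\Delta$, and
$$ S(E)=\frac{1}{H^{\dim Y}}\int_0^\infty{\rm vol}(H-tE)\,dt. $$
Suppose that $-(K_Y+\Delta)\sim_{\bQ}\kappa H$ with $\kappa>0$. By the valuative criterion \cite{F,L,BJ}, the pair is K-semistable if and only if $A_{Y,\Delta}\geq\kappa S$ for all $E$. It is K-stable if $A_{Y,\Delta}\geq(1+\eta)\kappa S$ for some $\eta>0$.

\subsection{Graded cones}

\begin{defn}
A graded cone consists of a lattice $\Lambda$, a finite set of integral linear functions on $\Lambda$ called the forms, a point $p\in\Lambda$ at which every form takes the value $1$, and a homomorphism $\deg:\Lambda\rightarrow\bZ$. We require $\deg$ to be positive on $C\setminus\{0\}$, where $C\subset\Lambda_{\bR}$ is the set on which all the forms are non-negative.
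\end{defn}

Some of the forms may be redundant. The graded ring $R=\bC[C\cap\Lambda]$, with monomial basis $\chi^\alpha$, is normal and Cohen--Macaulay. The interior lattice points of $C$ are the lattice points of $p+C$, so $R$ is Gorenstein, with canonical module generated by $\chi^p$. Put $L=\deg p$, let $Y$ be the toric variety $\Proj R$ and let $H={\cal O}(1)$. In the rest of this section we assume that $L\geq 3$ and that
\begin{equation}\label{deg1}
\hbox{each form vanishes at some point of $C\cap\Lambda$ of degree $1$.}
\end{equation}
Then the common zero set of $R_1$ has codimension at least two, and $H$ is a line bundle off this set. If $\mu$ is a form defining a facet, the section $\chi^\alpha$ vanishes to order $\mu(\alpha)$ along the corresponding toric divisor $D_\mu$. In particular the toric boundary $\partial$ is the divisor of $\chi^p$, and $-K_Y\sim LH$.

Let $\Pi=C\cap\{\deg=1\}$ and let $g$ be the barycentre of $\Pi$. Let $\cN$ be the convex hull of the points of $C\cap\Lambda$ of degree $2L-2$. Note that $2(p-g)$ also has degree $2L-2$. We call a linear function $v$ on $\Lambda_{\bR}$ {\it normalised} if $\min_\Pi v=0$.

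\begin{defn}
The graded cone is good if
\begin{enumerate}
\item $\mu(g)<1/2$ for every form $\mu$;
\item $\min_{\cN}v<2v(p-g)$ for every normalised $v\neq0$.
\end{enumerate}
\end{defn}
The second condition holds if $2(p-g)$ is an interior point of $\cN$ in the hyperplane $\deg=2L-2$.

\subsection{Stability of double covers}

\begin{prop}\label{stable}
Suppose that the graded cone is good, and let $D\subset Y$ be the divisor of a general element $F_0\in R_{2L-2}$. Then $(Y,\frac12D)$ is a K-stable log Fano pair.
\end{prop}

We have $-(K_Y+\frac12D)\sim_{\bQ}H$. Let $E$ be a prime divisor over $Y$, and put $a=A_{Y,\partial}(E)\geq0$. Restrict $\ord_E$ to the monomials of degree zero and extend the result to a normalised linear function $v$, which may be zero. The divisor of $\chi^\alpha$ then has order $v(\alpha)$ along $E$. Hence
$$ A_Y(E)=a+v(p). $$
Take a toric resolution on which the linear system $R_{2L-2}$ becomes a free system plus a fixed invariant $\bQ$-divisor. The fixed part has order $\min_{\cN}v$ along $E$. A general member of the free part has simple normal crossings with the toric boundary, so its order along $E$ is at most $a$. Therefore
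\begin{equation}\label{Abound}
A_{Y,\frac12D}(E)\ \geq\ \frac a2+v(p)-\frac12\min_{\cN}v\ \geq\ \frac a2+(1+\eta)v(g).
\end{equation}
Here $\eta>0$ is independent of $E$, by the second condition of goodness and the compactness of the set of normalised $v$ of unit length.

To estimate $S(E)$, use the first condition to choose a rational $\kappa>2$ with $\kappa\mu(g)\leq1$ for all forms. Consider the boundary $\Delta=\sum(1-\kappa\mu(g))D_\mu$, the sum being over the facets. The polytope of $-(K_Y+\Delta)$ is $\kappa(\Pi-g)$, whose barycentre is the origin. A toric log Fano pair with this property has a K\"ahler--Einstein metric \cite{BB}, and so is K-semistable \cite{B}. Since $A_{Y,\Delta}(E)=a+\kappa v(g)$, we obtain
\begin{equation}\label{Sbound}
S(E)\leq\frac a\kappa+v(g).
\end{equation}
Together (\ref{Abound}) and (\ref{Sbound}) give $A_{Y,\frac12D}\geq\min(\kappa/2,1+\eta)\,S$. Thus the pair is klt and K-stable, as asserted.

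\

Let $Y'$ be a product of projective spaces, possibly with only one factor, with $-K_{Y'}=LH'$ for a line bundle $H'$. We say that $R$ is a {\it degeneration} of $(Y',H')$ if there is a finitely generated flat graded $\bC[\tau]$-algebra $\cR$ whose fibre at $0$ is $R$ and whose other fibres are the section ring of $H'$.

\begin{prop}\label{limit}
Suppose that the graded cone is good and that $R$ is a degeneration of $(Y',H')$. Suppose that $C$ has an extremal ray whose primitive generator $\gamma$ has degree $r$, where $r$ does not divide $2L-2$. Then there are smooth K\"ahler--Einstein double covers $X_\tau$ of $Y'$, branched along members of $|(2L-2)H'|$, which converge as $\tau\rightarrow0$ to a Fano variety $X_0$ having a point of index $r$.
\end{prop}

Choose $F\in\cR_{2L-2}$ which restricts to a general $F_0$ at $\tau=0$ and defines a smooth divisor at $\tau=1$. Adjoin a variable $W$ of degree $L-1$ and put
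$$ \cX=\Proj\,\cR[W]/(W^2-F). $$
After removing finitely many non-zero values of $\tau$, the fibres $X_\tau$ with $\tau\neq0$ are smooth double covers of $Y'$, with $-K={\cal O}(1)$.

The central fibre is $X_0=\Proj B$, where $B=R[W]/(W^2-F_0)$. The divisor $D$ is reduced, since $(Y,\frac12D)$ is klt. So $B$ is a normal domain, and $\pi:X_0\rightarrow Y$ is a double cover with $K_{X_0}=\pi^*(K_Y+\frac12D)$. Using (\ref{deg1}) we have $H^0(X_0,-lK_{X_0})=B_l$. Choose $l$ so that ${\cal O}(l)$ is a relatively ample line bundle on $\cX$. It agrees with $-lK_{\cX}$ on the generic fibre, and all fibres are integral and normal, so the two agree over the base. Thus $\cX$ is a $\bQ$-Gorenstein smoothing of $X_0$.

K-polystability is preserved by crepant finite Galois covers of log Fano pairs \cite{LZ,Z}. Hence $X_0$ is K-polystable, by Proposition \ref{stable}. So is $X_\tau$. Indeed its branch divisor $D_\tau$ is smooth and $Y'$ is K-semistable, which gives
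$$ A_{Y',\frac12D_\tau}\geq\frac12A_{Y'}\geq\frac L2S. $$
By \cite{CDS} the $X_\tau$ have K\"ahler--Einstein metrics. Now Theorem 1.1 of \cite{LWX} says that, in a $\bQ$-Gorenstein smoothing with K-polystable fibres, the central fibre is the Gromov--Hausdorff limit of the smooth ones.

It remains to find the point. Sending the monomials off the ray to zero gives a homomorphism $R\rightarrow\bC[\chi^\gamma]$. It kills $F_0$, because $r$ does not divide $2L-2$. So it extends to $B$, with $W\mapsto0$, and defines a point $q\in X_0$. The section $\chi^\gamma$ does not vanish at $q$, so $rK_{X_0}$ is Cartier there. Conversely, suppose that $kK_{X_0}$ is Cartier at $q$. Adding a large divisible multiple of $-K_{X_0}$, we find $l\equiv k$ mod $r$ and $s\in B_l$ which generates $-lK_{X_0}$ at $q$. Then $s^r/\chi^{l\gamma}$ is a unit at $q$, so $s$ has non-zero image in $\bC[\chi^\gamma]$. Hence $r$ divides $l$, and so divides $k$. This completes the proof.

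\section{Mutations}

\subsection{A single step}

The operation described here is a form of the mutation of \cite{ACGK}, whose relation to flat families was found by Ilten \cite{I}. Take any graded cone. Let $t\in\Lambda$ have degree zero, and suppose that every form takes a value at most $1$ on $t$. Let $\lambda_1,\dots,\lambda_s$, with $s\geq1$, be the forms taking the value $1$; we say that these are {\it used} by the mutation. For each of the other forms $\mu$, write $\mu(t)=-c_\mu\leq0$.

Put $\Lambda'=\Lambda/\bZ t\oplus\bZ$, with last coordinate $e$. Give it the degree induced from $\Lambda$, and the forms
$$ e,\qquad\mu^{(i)}=\mu+c_\mu(\lambda_i-e)\quad(1\leq i\leq s). $$
These are well defined because $\mu+c_\mu\lambda_i$ vanishes on $t$. Define
$$ \phi:\Lambda_{\bR}\rightarrow\Lambda'_{\bR},\qquad\phi(\beta)=\bigl(\beta\ {\rm mod}\ t,\ \min_i\lambda_i(\beta)\bigr). $$
This is a piecewise linear bijection. It takes $\Lambda$ onto $\Lambda'$ and preserves degree and volume. We use it to regard the new forms as functions on $\Lambda_{\bR}$. Then
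\begin{equation}\label{mins}
e=\min_i\lambda_i,\qquad\mu=\min_i\mu^{(i)}.
\end{equation}
So $\phi(C)$ is the cone $C'$ defined by the new forms. They all take the value $1$ at $\phi(p)$, and we have a new graded cone, with ring $R'$.

\begin{lem}\label{step}
\begin{enumerate}
\item $R'$ is the associated graded ring of $R$ for the order of vanishing along the subtorus $\chi^t=1$.
\item Let $f$ be a face of $C$ on which some form $\mu$ with $c_\mu>0$ vanishes, and let $I\subset\{1,\dots,s\}$ be non-empty. Then $\phi$ maps the set of points of $f$ where $\lambda_i=e$ for all $i\in I$ linearly onto a face of $C'$.
\end{enumerate}
\end{lem}

For the first item, consider a coset of $\bZ t$ which meets $C$. It does so in a string $\alpha,\alpha+t,\dots,\alpha+Nt$, with $\min_i\lambda_i(\alpha)=0$. The span of these monomials has the basis $\chi^\alpha(1-\chi^t)^e$, for $0\leq e\leq N$. The initial term of this basis element is the monomial with exponent $(\alpha\ {\rm mod}\ t,e)=\phi(\alpha+et)$. Summing over the cosets gives the assertion.

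For the second, we may add to $I$ any $i$ for which $\lambda_i$ vanishes on $f$, without changing the set in question. Each $\mu^{(i)}$ is a sum of two terms which are non-negative on $C$. It follows that the set is cut out by the equations $\mu^{(i)}=0$, for all $i\in I$ and all $\mu$ vanishing on $f$, together with $e=0$ if some $\lambda_i$ vanishes on $f$. These equations define a face of $C'$. The map $\phi$ is linear on the set because $e=\lambda_i$ there.

\subsection{A chain of mutations}

Any positive integer $r$ can be written
$$ r=\sum_{h=0}^js_h2^h,\qquad s_h\in\{1,2\}; $$
choose $s_0\equiv r$ mod $2$ and continue with $(r-s_0)/2$. Here $j\leq\log_2r$. Fix $n\geq48j+84$.

We use variables $x_{h,1},\dots,x_{h,s_h},w_h$ for $0\leq h\leq j$, and $y_h,z_h$ for $1\leq h\leq j$. The same letters will denote the exponents of these variables, as coordinates on the lattice of monomials, and $[y_h]$ and so on will denote the basis vectors. To {\it adjoin} a variable to a graded cone is to take the product with a half line whose generator has degree $1$; its exponent is a new form.

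We make mutations $B_0,A_1,B_1,\dots,A_j,B_j$, starting from the zero lattice and adjoining each variable when it is first needed. Say that a lattice vector {\it selects} a form if that form takes the value $1$ on it and every other form takes the value $0$ or $-1$. After step $B_h$ there will be a vector $m_h$ of degree $1$ selecting a form $b_h$. After step $A_h$ there will be a vector $m'_h$ of degree $0$ selecting a form $u_h$.

\

{\bf Step $B_h$.} Mutate by
$$ t=m'_h+[x_{h,1}]+\dots+[x_{h,s_h}]-s_h[w_h], $$
where $m'_0=0$. The forms used are the $x_{h,i}$ and, if $h\geq1$, the form $u_h$. We have $c_{w_h}=s_h$, and every other $c_\mu$ is $0$ or $1$. Let $b_h$ be the new form $e$, and let $m_h=([w_h],1)$. On $m_h$ the forms $w_h^{(i)}$ take the value $1-s_h$ and the other $\mu^{(i)}$ take the value $-c_\mu$. So $m_h$ selects $b_h$.

\

{\bf Step $A_h$.} Mutate by
$$ t=m_{h-1}+[y_h]-2[z_h]. $$
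The forms used are $\lambda_1=b_{h-1}$ and $\lambda_2=y_h$. We have $c_{z_h}=2$, and every other $c_\mu$ is $0$ or $1$. Let $a_h$ be the new form $e$, and put $u_h=z_h^{(1)}$, $u'_h=z_h^{(2)}$ and $m'_h=([z_h]-[y_h],0)$. On $m'_h$ we have $u_h=1$, $u'_h=-1$ and $a_h=0$, while $\mu^{(1)}=0$ and $\mu^{(2)}=-c_\mu$ for the other $\mu$. So $m'_h$ selects $u_h$.

\

At most $5j+3$ variables have appeared. Finally adjoin {\it spare} variables to bring the total to $n+1$. For the rest of this section $\Lambda,C,R$ refer to the resulting graded cone, and its forms will be called {\it final}. We have $L=n+1$. There are at least two spare variables, so (\ref{deg1}) holds.

The composite $\Phi:\bR^{n+1}\rightarrow\Lambda_{\bR}$ of the maps $\phi$ takes the positive orthant onto $C$. Every form which occurs in the construction is thereby a piecewise linear function of the exponents. Writing $d_h=b_{h-1}-y_h$, we have $b_0=\min_ix_{0,i}$ and, for $h\geq1$,
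\begin{equation}\label{formulas}
\begin{aligned}
a_h&=\min(b_{h-1},y_h),&\qquad b_h&=\min(u_h,x_{h,1},\dots,x_{h,s_h}),\\
u_h&=z_h+2\max(d_h,0),&\qquad u'_h&=z_h+2\max(-d_h,0).
\end{aligned}
\end{equation}

\begin{prop}\label{degen}
The ring $R$ is a degeneration of $(\bP^n,{\cal O}(1))$.
\end{prop}
This comes from iterating the first part of Lemma \ref{step}; see (5.3).

\begin{lem}\label{ray}
The cone $C$ has an extremal ray whose primitive generator has degree $r$.
\end{lem}

Let $\gamma_h$ be the point with exponents $x_{l,i}=2^l$ for $l\leq h$, and all other exponents zero. We claim that after step $B_h$ it spans an extremal ray, and that $b_h(\gamma_h)=2^h$. For $h=0$, apply the second part of Lemma \ref{step} to the face spanned by the $[x_{0,i}]$, with $I$ the full set.

Assume the claim for $h-1$. At step $A_h$ apply the Lemma to the ray through $\gamma_{h-1}$, with $I=\{2\}$. The ray remains extremal, and $u_h(\gamma_{h-1})=2^h$ by (\ref{formulas}). At step $B_h$ apply it to the face spanned by $\gamma_{h-1}$ and the $[x_{h,i}]$, with $I$ the full set. The equations $u_h=x_{h,i}$ cut out the ray through $\gamma_h$, which proves the claim. The required vanishing form is $z_h$ at step $A_h$ and $w_h$ at step $B_h$.

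The point $\gamma_j$ has degree $\sum s_h2^h=r$. Its image is primitive because $x_{0,1}=1$ and $\Phi$ is a positively homogeneous bijection of lattices.

\

{\bf A simple example.} For $r=3$ write $x,x'$ for $x_{0,1},x_{1,1}$, and drop the other suffixes. Step $B_0$ is a linear change of coordinates. Step $A_1$ imposes the relation $xy=z^2$, so that the binary quadratic form with coefficients $x,z,y$ acquires a double root. Step $B_1$ makes this root coincide with that of a linear form with coefficients $x',w$. The ray corresponds to the resultant $xx'^2-2zx'w+yw^2$, of degree $3$.

\subsection{The barycentre}

\begin{lem}\label{bary}
Every final form $\mu$ satisfies $0<\mu(g)<1/12$.
\end{lem}

Positivity holds because $g$ is an interior point. Since $\Phi$ preserves degree and volume, $\mu(g)$ is the mean of $\mu$ over the standard simplex in $\bR^{n+1}$. On this simplex each exponent has mean $1/(n+1)$.

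A final form begins as an exponent, or as some $a_h$ or $b_h$. By (\ref{formulas}) this initial term is at most a single exponent. At each later step the form acquires a term $c(\lambda_i-e)\leq c\lambda_i$. At a step $A_h$, the form $\lambda_i$ is at most a single exponent. At a step $B_h$ it is an exponent or is $u_h\leq z_h+2x_{h-1,1}$. The coefficient $c$ is at most $1$, except possibly on one occasion, when the form is $z_h$ or $w_h$ itself and $c\leq2$. Hence
$$ (n+1)\mu(g)\leq1+j+3(j+1)+3=4j+7, $$
and $n+1>12(4j+7)$ by our choice of $n$.

\begin{lem}\label{round}
A point of degree $2n$ at which every final form lies in the open interval $(\frac{11}{6},2)$ belongs to $\cN$.
\end{lem}

Write the point as $\Phi(\beta)$ and put $\epsilon=1/6$. We first locate $\beta$, and then round it to nearby lattice points within a region where $\Phi$ is linear.

Consider one of the forms $a_h,u'_h,w_h,w_h^{(i)},b_j$. Neither it nor any form derived from it is ever used. By repeated application of (\ref{mins}), its value at $\beta$ is the value of some final form, and so lies in $(2-\epsilon,2)$. Comparing $w_h^{(i)}$ with $w_h$, we see that the $x_{h,i}$ and $u_h$ lie in $[b_h,b_h+\epsilon)$. We claim that
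$$ 2-\epsilon<b_h<2+2\epsilon. $$
This is true for $h=j$. If it is true for some $h\geq1$, then $2d_h=u_h-u'_h$ lies in $(-\epsilon,4\epsilon)$. Since $b_{h-1}=a_h+\max(d_h,0)$, the claim follows for $h-1$. Notice also that $z_h=\min(u_h,u'_h)$.

For $h\geq1$ put $\xi_{h,i}=x_{h,i}-u_h$. We have shown that at $\beta$
\begin{equation}\label{near}
|x_{0,i}-2|,\quad|z_h-2|,\quad|w_h-2|,\quad|d_h|,\quad|\xi_{h,i}|\quad\hbox{are all less than }\tfrac12.
\end{equation}
The functions $x_{0,i},z_h,w_h,d_h,\xi_{h,i}$, with the spare exponents, form a system of piecewise linear coordinates. The remaining exponents are recovered in turn from (\ref{formulas}) and
$$ y_h=b_{h-1}-d_h,\qquad x_{h,i}=u_h+\xi_{h,i}. $$
Integer coordinates give integer exponents. Fix a weak sign for each $d_h$, a weak ordering of the $x_{0,i}$ and, for each $h\geq1$, a weak ordering of $0$ and the $\xi_{h,i}$. These choices define a chamber, on which the exponents and $\Phi$ are linear functions of the new coordinates. Take a chamber containing $\beta$.

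Let $U$ be uniformly distributed in $[0,1)$. Replace each of the coordinates $\zeta$ in (\ref{near}) by $\lfloor\zeta+U\rfloor$, with the same $U$ throughout. This operation is monotone, fixes integers and has mean $\zeta$. In particular we stay in the chamber. The new values of $x_{0,i},z_h,w_h$ lie in $\{1,2,3\}$, and those of $d_h,\xi_{h,i}$ lie in $\{-1,0,1\}$. We check that the other exponents are non-negative.
\begin{itemize}
\item If $U\leq1/2$, the rounded $d_h$ are at most $0$. We have $u_h\geq1$, so $x_{h,i}\geq0$. Hence all $b_h\geq0$, and $y_h\geq b_{h-1}\geq0$.
\item If $U>1/2$, the rounded $x_{0,i}$ and $z_h$ are at least $2$ and the rounded $\xi_{h,i}$ are at least $0$. Hence all $x_{h,i}$ and $b_h$ are at least $2$, and $y_h\geq1$.
\end{itemize}
In both cases every one of these exponents is at most $6$, so their sum is at most $6(5j+3)\leq2n$. Give all the remaining degree to one spare variable, chosen independently of $U$ with probability proportional to its exponent in $\beta$, and set the other spare exponents to zero.

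We now have a random lattice point $\tilde\beta$ of degree $2n$, lying in the orthant and in the chamber. Its coordinates have the same means as those of $\beta$; for the spare ones this is because $\beta$ also has degree $2n$. By linearity on the chamber, $\Phi(\beta)$ is the mean of the points $\Phi(\tilde\beta)\in C\cap\Lambda$. The Lemma is proved.

\begin{prop}\label{good}
The graded cone constructed in (3.2) is good.
\end{prop}

The first condition is contained in Lemma \ref{bary}. That Lemma also shows that every final form takes a value in $(\frac{11}{6},2)$ at $2(p-g)$. This is an open condition, so by Lemma \ref{round} the point is interior to $\cN$.

\section{Applications}

\subsection{Limits of large index}

\begin{thm}
Let $r$ and $n$ be positive integers with $n\geq48\log_2r+84$, and suppose that $r$ does not divide $2n$. There are smooth K\"ahler--Einstein double covers $X_\tau$ of $\bP^n$, branched in degree $2n$, whose Gromov--Hausdorff limit as $\tau\rightarrow0$ has a point of index $r$. For every $k$ not divisible by $r$,
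$$ \min_{X_\tau}\rho_k\rightarrow0\quad\hbox{as}\ \tau\rightarrow0. $$
\end{thm}

Propositions \ref{degen} and \ref{good} and Lemma \ref{ray} verify the hypotheses of Proposition \ref{limit}, with $Y'=\bP^n$ and $L=n+1$. This gives the first statement. The second follows from the first part of Lemma \ref{bergman}.

Any $r\geq3$ fails to divide one of two consecutive even numbers, so it occurs as an index in dimension at most $48\log_2r+86$.

\subsection{The least uniform power}

Write $M(N)$ for the least common multiple of $1,\dots,N$. We use the elementary bounds $2^N\leq M(N)\leq3^N$, valid for $N\geq7$ \cite{N,H}.

\begin{thm}
Let $n$ be sufficiently large. Every uniform power for the smooth K\"ahler--Einstein double covers of $\bP^n$ branched in degree $2n$ is divisible by all positive integers up to $2^{n/50}$. The least uniform power for all K\"ahler--Einstein Fano $n$-folds satisfies
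$$ 2^{2^{n/50}}\leq k(n)\leq4^{(n+1)^n}. $$
\end{thm}

Put $N=\lfloor2^{(n-84)/48}\rfloor$. For large $n$ this exceeds both $4n$ and $2^{n/50}$. By Theorem 1, a uniform power $k$ is divisible by each $r\leq N$ which does not divide $2n$. One such $r$ is $4n$, so the divisors of $2n$ divide $k$ as well. Thus $M(N)$ divides $k$, which gives the first assertion and the lower bound.

The upper bound combines known results. Let $X_\infty$ be a limit of anticanonical degree $V$, and let $q\in X_\infty$ have index $r$. Liu's inequality \cite{Liu} and the finite degree formula for the normalised volume \cite{XZ1}, applied to the index one cover, give
$$ V\leq\Bigl(1+\frac1n\Bigr)^n\,\widehat{{\rm vol}}(q),\qquad\widehat{{\rm vol}}(q)\leq\frac{n^n}{r}. $$
So $r\leq(n+1)^n/V$. Koll\'ar's effective base point free theorem \cite{K} implies that, if $-mK_{X_\infty}$ is Cartier, its multiple by $2(n+1)(n+2)!$ is globally generated. By compactness and the second part of Lemma \ref{bergman},
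\begin{equation}\label{upper}
2(n+1)(n+2)!\ M\bigl(\lfloor(n+1)^n/V_0\rfloor\bigr)
\end{equation}
is a uniform power for the manifolds of degree at least $V_0$. The degree of a Fano manifold is a positive integer, so we may take $V_0=1$. For large $n$ the number (\ref{upper}) is then at most $4^{(n+1)^n}$.

\subsection{Miscellaneous remarks}

\begin{enumerate}
\item {\bf Letting the power vary.} One can weaken the partial $C^0$ estimate by allowing the power to depend on the manifold, subject to a bound $k\leq k_0$, with $b$ still uniform. Theorem 1, with $r=\lceil2^{n/50}\rceil$, shows that even then $k_0\geq2^{n/50}$ for large $n$.

\item {\bf Moduli.} The smooth double covers in Theorem 2 have long been known to be K\"ahler--Einstein \cite{AGP}, and their anticanonical rings have a single relation. Yet the anticanonical ring of the limit in Theorem 1 needs a generator of degree $r$, because it maps onto $\bC[\chi^\gamma]$. Moreover, to put all the limits of this family in one Hilbert scheme by the systems $|-kK|$, one needs a doubly exponential $k$.

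\item {\bf What is left open.} For the class of all K\"ahler--Einstein Fano manifolds we have placed $\log\log k(n)$ between multiples of $n$ and of $n\log n$, and we do not know the true order. Also, our results concern the power at which the metric limit becomes visible. They do not bound from below the exponent of a test configuration needed to destabilise a given smooth Fano manifold, which is the other side of the question in \cite{D}.
\end{enumerate}

\section{Examples and subsidiary results}

\subsection{Manifolds of large degree}

The gap between $n$ and $n\log n$ disappears if the degree is within an exponential factor of that of $\bP^n$.

\begin{thm}
Let $k'(n)$ be the least uniform power for the K\"ahler--Einstein Fano $n$-folds of degree at least $n!/13^n$. For all large $n$,
$$ 2^{2^{n/50}}\leq k'(n)\leq4^{36^n}. $$
\end{thm}

The upper bound is (\ref{upper}), since $13^n(n+1)^n/n!\leq(13e)^n<36^n$. For the lower bound, take $r>24$ and expand it in base $-2$, with digits $\varepsilon_i\in\{0,1\}$. This gives integers
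$$ N_1=1,\qquad N_{i+1}=-2N_i+\varepsilon_i,\qquad N_j=r. $$
We have $r>2^{j-1}/3$, so $j<\log_2(6r)$. Put $\nu_0=1/r$ and $\nu_j=0$. For $0<i<j$ let $\nu_i\in(0,1]$ be congruent to $-N_i/r$ modulo $\bZ$. Then
$$ \theta_0=\nu_0+\nu_1,\qquad\theta_i=\nu_{i+1}+2\nu_i+\varepsilon_i\nu_0\quad(0<i<j) $$
are integers between $1$ and $3$. Write these equations as $\theta=T\nu$, where $\nu=(\nu_0,\dots,\nu_{j-1})$. The square matrix $T$ has non-negative integer entries and row sums at most $4$. It is invertible: a vector $\sigma$ in its kernel has $\sigma_i=-N_i\sigma_0$ for $i\geq1$, and then $r\sigma_0=0$.

Take $j$ blocks of variables $x$. The $i$th block has $13\theta_i$ variables, whose multidegree is the $i$th basis vector of $\bZ^j$. For each column $T_h$ of $T$, choose two squarefree monomials $f_h,f'_h$ of multidegree $T_h$, with no variable appearing in more than one of the $2j$ monomials. Call the other variables {\it free}; there are at least $13\theta_i-8\geq5\theta_i$ of them in block $i$. Add variables $y_h$ of multidegree $T_h$, and let $\cR_l$ be the part of multidegree $l\theta$ in
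$$ \bC[x,y,\tau]/(f_h-f'_h-\tau y_h). $$
This is a flat family of complete intersections, so $\cR=\bigoplus\cR_l$ is flat. For $\tau\neq0$ we can eliminate the $y_h$. Thus the central fibre $R$ is a degeneration of $Y'=\prod\bP^{13\theta_i-1}$, with $H'={\cal O}(\theta)$ and $L=13$.

The ring $R$ comes from a graded cone. The forms are the exponents of the free variables, the exponents of the $y_h$, and the sums of the exponents of one variable in $f_h$ and one in $f'_h$. The point $p$ is the product of the free variables, the $y_h$ and the $f_h$. Monomials in the free variables show that (\ref{deg1}) holds. The monomials in the $y_h$ alone lie on an extremal ray, with primitive generator $y^{r\nu}$ of degree $r$.

We check that the cone is good. The monomials of multidegree $l\theta$ which are divisible by none of the $f_h$ form a basis of $R_l$. By symmetry, a free variable has mean exponent at most $l/5$ in this basis. The same bound holds for any other variable $y$. To see this, fix a monomial $\zeta$ in the free variables with the multidegree of $y$. For each $a\geq1$, replacing $y^a$ by $\zeta^a$ injects the basis elements divisible by $y^a$ into those divisible by $\zeta^a$; now sum over $a$. Letting $l\rightarrow\infty$, we get $\mu(g)\leq2/5$ for every form.

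Next let $v\neq0$ be normalised, vanishing at $\alpha\in\Pi$. Then $v$ is a non-negative combination of forms which vanish at $\alpha$. Represent $24\alpha$ by non-negative real exponents of the variables, and round those of the $y_h$ down to integers. We complete the result to a monomial of multidegree $24\theta$, block by block. If some variable in block $i$ had positive exponent, use a power of that variable. Otherwise the missing degree in block $i$ is at most $4$, and we use a product of distinct free variables. Every form vanishing at $\alpha$ is at most $1$ on this monomial. Hence
$$ \min_{\cN}v\leq v(p)<\tfrac65v(p)\leq2v(p-g). $$

So Proposition \ref{limit} gives a limit with a point of index $r$, in a dimension $n_1\leq38j$. With $n_{(i)}=13\theta_i-1$, its degree is
$$ 2\,n_1!\prod_i\frac{\theta_i^{n_{(i)}}}{n_{(i)}!}\geq\frac{n_1!}{13^{n_1}}. $$
Taking products with $\bP^{n-n_1}$ preserves both the index and this bound on the degree. Therefore $k'(n)$ is divisible by every $r$ with $24<r\leq2^{n/38}/6$. For large $n$, each smaller $r$ has a multiple in this range, and the lower bound follows.

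\subsection{Proof of Lemma \ref{bergman}}

For the first part, take $q\in X_\infty$ and points $q_i\rightarrow q$. There are sections $s_i$ of unit $L^2$ norm with $|s_i(q_i)|^2\geq b$. By (\ref{grad}), $|s_i|^2\geq b/4$ on balls of a fixed radius about $q_i$. A subsequence converges over the regular set to a holomorphic section of $K^{-k}$ with no zeros near $q$. Since $X_\infty$ is normal, $-kK_{X_\infty}$ is Cartier at $q$.

For the second, note that for large $i$ the polynomials $l\mapsto\chi(X_i,-lkK)$ and $l\mapsto\chi(X_\infty,-lkK)$ agree at the multiples of $k_1$, and hence everywhere. By Kawamata--Viehweg vanishing, $h^0(X_i,-kK)=h^0(X_\infty,-kK)$.

Suppose that $\rho_k(q_i)\rightarrow0$ along a subsequence. We may assume that $q_i\rightarrow q$, and that orthonormal bases converge over the regular set. The limits are orthonormal, by (\ref{grad}) and the convergence of volume, and they extend over $X_\infty$ by normality. So they form a basis, and one of them generates $-kK_{X_\infty}$ at $q$. As the potentials are bounded, its norm has a positive lower bound at regular points near $q$. The gradient bound in (\ref{grad}) then gives a positive lower bound for $\rho_k(q_i)$, a contradiction.

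\subsection{Proof of Proposition \ref{degen}}

We show by induction that the ring obtained after $\sigma$ mutations is the associated graded ring of the polynomial ring in the variables introduced so far. The filtration is compatible with degree and is indexed by $\bZ^\sigma$ in the lexicographic order. The induced grading is given by a homomorphism $\nu$ from the current lattice to $\bZ^\sigma$.

At the next step we are free to assign weights in $\bZ^\sigma$ to the new variables. One of these occurs in $t$ with coefficient $1$, so we can arrange that $\nu(t)=0$. Then $1-\chi^t$ is homogeneous for $\nu$. We may therefore refine the filtration by the order of vanishing of the initial term along $\chi^t=1$. By Lemma \ref{step}, the new associated graded ring is the mutated ring, graded by $(\nu,e)$. This completes the induction. The spare variables are given weight zero.

The passage to a one-parameter family is standard; compare \cite{A}. Let $P$ be the polynomial ring in all $n+1$ variables. Lift a finite set of monomial generators of $R$ to homogeneous elements of $P$. They generate $P$, so we have presentations $R=Q/J$ and $P=Q/I$ with the same graded polynomial ring $Q$. Each of finitely many homogeneous generators of $J$ becomes an element of $I$ after adding terms of the same degree and of higher weight.

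Choose a homomorphism $\bZ^\sigma\rightarrow\bZ$ which preserves these finitely many strict inequalities. For the resulting integer weights, the ideal of lowest order terms of $I$ contains $J$. It equals $J$, because $P$ and $R$ have the same Hilbert function. The Gr\"obner degeneration of $I$ is the required algebra $\cR$.

\end{document}
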